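\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Brownian motion of the actions for Lebesgue-typical orbits of nearly
integrable Hamiltonian systems, with application to rocking blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study time-periodic Hamiltonians $H_0(I)+\eps V(\theta,t)$ with $n$ degrees
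of freedom, where $H_0$ has definite Hessian. For every $r\ge2$, every
$n\ge18r+15$ and a generic potential $V$ of class $C^r$, we prove that the
actions, with time rescaled, converge to Brownian motion as $\eps\to0$ through
a sequence of intervals. The only randomness lies in the initial condition,
which may have any absolutely continuous distribution. For these values of
$\eps$, Arnol'd diffusion therefore occurs in polynomial time for all but a
vanishing proportion of the orbits. For $n\ge4r+3$ we obtain the same limit for
suitable $C^r$-small potentials. By KAM theory, a lower bound on $n$ that is
linear in $r$ cannot be avoided. The proof adds a weak, rapidly oscillating
random potential to a trigonometric polynomial, shows that a typical orbit never
meets the same part of it twice, and shows that the resonances of the polynomial
leave no trace in the limit. We apply the results to arrays of rocking blocks.
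We also prove that almost every motion of two blocks linked by a spring ends in
overturning under a generic $C^r$ ground acceleration with more than $2r+1$
frequencies.
\end{abstract}

\section{Introduction}
Can Arnol'd diffusion be the behaviour of \emph{most} orbits of a nearly
integrable Hamiltonian system, and is it then a diffusion in the probabilistic
sense? We show that both things happen for generic perturbations of any fixed
finite smoothness, provided that there are enough degrees of freedom.

The actions of an integrable system do not move. Arnol'd~\cite{Arn64} found
arbitrarily small perturbations for which they change by an amount of order one
along some orbits. Chirikov~\cite{Chi79} predicted that, over an ensemble of
initial conditions in the unstable region, they evolve like a diffusion process.

The existence of drifting orbits is now known in considerable generality, by
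variational methods \cite{BKZ16,CX15,KZ20} and by geometric ones
\cite{DLS06,GLS20,DZ24,Par26}. Granados, Hogan and Seara~\cite{GHS14} carried the
main geometric tool, the scattering map, over to coupled piecewise-smooth
oscillators. They proposed Arnol'd diffusion as a way in which an earthquake
might overturn linked rocking blocks. To be observed, such a mechanism must act
on a substantial set of initial conditions, and the existence theorems do not
provide one.

Much less is known about Chirikov's prediction. Marco and Sauzin~\cite{MS04}
built Gevrey examples containing a random walk. Diffusion limits have been
obtained for measures carried by normally hyperbolic laminations, in Arnol'd's
model \cite{KZZ15,CGK17} and recently in the restricted three-body
problem~\cite{GKMR26}. Capi\'nski and Gidea~\cite{CG23} obtained Brownian motion
on specially chosen sets whose Lebesgue measure is positive but tends to zero
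with the perturbation. To our knowledge, limits of this kind for a fixed smooth
distribution of initial conditions, with the angles ranging over a compact
space, have required strongly hyperbolic fast dynamics, as in
\cite{Dol05,BDZ20}. Converse KAM theorems \cite{Her83,CW13} remove invariant
tori in low regularity, but do not say where typical orbits go. The ergodic
perturbations of Katok~\cite{Kat73} start from degenerate integrable systems.

In this paper the integrable system is non-degenerate and has no hyperbolicity,
the perturbation is a generic $C^r$ potential, and the initial condition has an
arbitrary density. We prove that the actions converge to Brownian motion.
The starting idea is borrowed from the stochastic acceleration problem of Kesten
and Papanicolaou~\cite{KP80}; see also \cite{DGL87,KR06,EP10,EGH25}. A particle
in a frozen random medium feels independent impulses for as long as it stays away
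from its own past. We use this idea on a torus, which in high dimension leaves
room for a long orbit to avoid itself.

There are two difficulties. First, the orbit winds around the torus a great many
times before its action changes appreciably, and all close returns must be
excluded. We do this by using the twist to turn small impulses into a large
uncertainty in the angles. Second, a generic potential has a smooth part that is
far stronger than its rough part. The resonances of the smooth part cut the
action space into pieces, and the orbit has to cross them. We handle them with
approximate first integrals and an $L^2$ estimate that comes from the
preservation of volume.

Our theorems concern finite smoothness and many frequencies. They do not settle
Chirikov's prediction for the thin stochastic layers of $C^\infty$ or analytic
systems, and our numerical constants are surely not optimal.

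Section~\ref{sec:system} describes the system and states the main results.
Section~\ref{sec:notation} introduces the random potential and the approximate
integrals. In section~\ref{sec:renewed} we find the diffusion limit of an
auxiliary system whose random potential is renewed in every period. In
section~\ref{sec:returns} we show that its angles make no close returns, and in
section~\ref{sec:fixed} we pass to a single periodic potential and complete the
proofs. Section~\ref{sec:example} deals with rocking blocks.

\section{System description}\label{sec:system}
\subsection{The nearly integrable system}
Let $\TT=\RR/\ZZ$ and $z=(I,\theta)\in\RR^n\times\TT^n$. We consider
\begin{equation}\label{eq:H}
H_\eps(I,\theta,t)=H_0(I)+\eps V(\theta,t),\qquad
\dot\theta=\omega(I),\quad \dot I=-\eps\nabla_\theta V(\theta,t),
\end{equation}
where $\omega=\nabla H_0$, under the following conditions.
\begin{enumerate}[C.1]
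\item $H_0\in C^\infty(\RR^n)$, and its Hessian $H_0''$ is everywhere positive
definite or everywhere negative definite.
\item $V\in C^r(\TT^n\times\TT)$ for an integer $r\ge2$.
\end{enumerate}
The basic example is $H_0=|I|^2/2$. The flow is complete and preserves Lebesgue
measure.

Given a time scale $T$, put
\begin{equation}\label{eq:X}
X(s)=I(Ts)-I(0),\qquad s\ge0.
\end{equation}
If $z(0)$ is distributed with a probability density $\rho$, then $X$ is a random
element of $C([0,\infty),\RR^n)$, a space which we give the topology of locally
uniform convergence. We call a sequence of systems with time scales
\emph{Brownian} if, \emph{for every probability density $\rho$}, the process $X$
converges in law to the standard Brownian motion $B$ in $\RR^n$.

\subsection{Main results}
\begin{thm}\label{thm:generic}
Let $r\ge2$ and $n\ge18r+15$, let $H_0$ satisfy C.1, and set
\[
\beta=\frac{n+1-6r}{12r+15}>1.
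\]
For every $V$ in a dense $G_\delta$ subset of $C^r(\TT^n\times\TT)$ there are
numbers $\eps_m\to0$ and $c_m\in[1,1/\eps_m]$ with the following property.
For any choice of $\eps=\eps(m)\in[\eps_m^\beta,\eps_m]$, the systems
\eqref{eq:H} with time scales $T=c_m/\eps^2$ form a Brownian sequence.
\end{thm}

\begin{thm}\label{thm:small}
Let $r\ge2$ and $n\ge4r+3$, and let $H_0$ satisfy C.1. There are $C^\infty$
potentials $V_m$ with $\|V_m\|_{C^r}\to0$, and time scales $T_m$, for which the
systems $H_0+V_m$ form a Brownian sequence.
\end{thm}

\begin{cor}\label{cor:drift}
Take $V$ and $\eps\to0$ as in Theorem~\ref{thm:generic}. Let
$K\subset\RR^n$ be compact and $R>0$. The measure of the set of
$z(0)\in K\times\TT^n$ with $|I(t)-I(0)|\le R$ for all $0\le t\le\eps^{-4}$
tends to zero. In particular, the total measure of the invariant tori, of any
kind, contained in $K\times\TT^n$ tends to zero.
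\end{cor}
\begin{proof}
We may assume that $K$ is a ball. Since $T\le\eps^{-3}$, the upper limit of the
relative measure is at most $\PP(\max_{s\le S}|B(s)|\le R)$ for every $S$. Let
$S\to\infty$.
\end{proof}

\begin{remark}
When $r$ exceeds twice the number of frequencies, here $n+1$, KAM tori fill most
of the phase space for small $\eps$ \cite{Pos82,Bou20}. The restriction $n\ge Cr$
is therefore necessary, apart from the value of $C$.
\end{remark}

\begin{remark}
For a residual set of potentials the limit cannot hold through all $\eps\to0$.
Consider the potentials for which, at some $\eps<1/m$, more than a proportion
$1-1/m$ of a fixed ball of initial conditions satisfies $|I(t)-I(0)|<1/m$ up to
time $\eps^{-m}$. They form an open set, and by the KAM theorem this set contains
the trigonometric polynomials. Thus a generic potential alternates, as $\eps$
decreases, between stable and diffusive behaviour on polynomial time scales. The
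diffusive values in Theorem~\ref{thm:generic} have upper logarithmic density at
least $1-1/\beta$, which is close to $1$ when $n/r$ is large.
\end{remark}

\section{Some notation and properties}\label{sec:notation}
\subsection{A random potential}\label{sec:potential}
Let $M$ be a large integer and put
\[
\ell=1/M,\qquad L=\lceil\log M\rceil,\qquad \tau=\ell/L,\qquad t_j=j\tau.
\]
We call $[t_j,t_{j+1}]$ the $j$th \emph{pulse} and $t_j$ a \emph{pulse time}.
There are $ML$ pulses in one period. Fix $0\le w\in C_c^\infty(0,1)$ with
integral one, and let $w_j(t)=\tau^{-1}w(t/\tau-j)$.

Fix a smooth radial function $\varphi$, supported in the unit ball of $\RR^n$,
with $\int\nabla\varphi\otimes\nabla\varphi=\mathrm{Id}$. For $0\le j<ML$ let
\begin{equation}\label{eq:Wj}
W_j(\theta)=\sum_{i\in(\ZZ/M\ZZ)^n}\xi_{j,i}\,\varphi(M\theta-i-y_{j,i}).
\end{equation}
Here $\varphi$ is regarded as a function on $\RR^n/M\ZZ^n$, the $\xi_{j,i}$ are
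uniform in $\{-1,1\}$, the $y_{j,i}$ are uniform in $[0,1]^n$, and all of them
are independent. For each $\theta$, the field $g_j=\ell\nabla W_j$ satisfies
\begin{equation}\label{eq:g}
\EE g_j=0,\qquad \EE\,g_j\otimes g_j=\mathrm{Id},\qquad |g_j|\le C,\qquad
|Dg_j|\le CM.
\end{equation}
Set $W_{j+ML}=W_j$ and
\begin{equation}\label{eq:W}
\W(\theta,t)=\ell\sum_jw_j(t)W_j(\theta),\qquad\text{so that}\qquad
\|\W\|_{C^r}\le CL\tau^{-r}.
\end{equation}

Given a trigonometric polynomial $P(\theta,t)$ and numbers $\mu\ge0$, $a>0$, we
study
\begin{equation}\label{eq:Hrand}
H_0(I)+\mu P(\theta,t)+a\W(\theta,t)\qquad\text{on the time scale}\qquad
T=\tau/a^2.
\end{equation}
A sequence of parameters $(M,a,\mu)$ with $M\to\infty$ is \emph{admissible} if,
for some $\gamma>0$, it satisfies $T\ge M^{3+\gamma}$ and one of the following
conditions:
\begin{align}
&P=0,\quad\mu=0,\quad T^2\le M^{n-4-\gamma};\label{eq:A1}\\
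&\mu^3T\le M^{-3},\quad T^{13/6}\le M^{n-9/2-\gamma}.\label{eq:A2}
\end{align}
In sections~\ref{sec:notation}--\ref{sec:returns} we fix $P$ and an admissible
sequence, and all limits are taken along it. Constants $C,c>0$ do not depend on
$(M,a,\mu)$. We write
\[
N=\lfloor T^{1/3}\rfloor,\qquad \eta=\ell/N.
\]
Admissibility and the inequality $aN\le\tau^{1/2}T^{-1/6}$ give, for large $M$,
\begin{equation}\label{eq:sizes}
\mu\le\eta,\qquad a\le\eta/L,\qquad L^2/N^2\le\eta,\qquad \mu^3T\to0.
\end{equation}

The \emph{renewed system} is defined by the same formulae, except that all the
fields $W_j$, $j\ge0$, are independent. It is not periodic in time, but
$z(t_j)$ is a Markov chain. We write $\EE_j$ for the expectation conditional on
the past up to time $t_j$. The initial condition is always independent of the
fields, and until section~\ref{sec:fixed} its density $\rho$ is bounded and
compactly supported. Each pulse preserves volume. Hence the density of $z(t_j)$
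has $L^2$ and $L^\infty$ norms no larger than those of $\rho$.

\subsection{The effect of one pulse}
Denote by
\[
\A f=\partial_tf+\omega\cdot\nabla_\theta f-\mu\nabla_\theta P\cdot\nabla_If
\]
the derivative along the flow of $H_0+\mu P$, which we call the \emph{background
flow}. Along a solution of \eqref{eq:Hrand},
\begin{equation}\label{eq:df}
\frac{d}{dt}f(z(t),t)=\A f-aw_j(t)\,\nabla_If\cdot g_j(\theta(t)),\qquad
t\in[t_j,t_{j+1}].
\end{equation}
Let $J_j[f]$ be the integral of the last term, with its sign, over the pulse.

\begin{lem}\label{lem:pulse}
In the renewed system, suppose that $I(t_j)$ lies in a fixed compact set, near
which $f$ is bounded in $C^3$. Then
\begin{align}
|J_j[f]|&\le Ca\max_{t_j\le t\le t_{j+1}}|\nabla_If(z(t),t)|,\label{eq:J0}\\
J_j[f]&=-a\,\nabla_If\cdot g_j+O(a/L),\label{eq:J1}\\
\EE_jJ_j[f]&=\tfrac12a^2\Delta_If+O(a^2/L).\label{eq:J2}
\end{align}
The right-hand sides of \eqref{eq:J1} and \eqref{eq:J2} are evaluated at the
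start of the pulse. The bound \eqref{eq:J0} also applies to any part of the
pulse. The same estimates hold, with the opposite sign in \eqref{eq:J1}, if the
pulse is run backwards from a non-random point at time $t_{j+1}$.
\end{lem}
\begin{proof}
The bound \eqref{eq:J0} is immediate. During the pulse $\theta$ moves by
$O(\tau)$, so $g_j(\theta(t))$ changes by $O(M\tau)=O(1/L)$. This gives
\eqref{eq:J1}.

Let $z^0(t)$ be the background solution with the same initial point, and let
$g=g_j(\theta(t_j))$. By Gronwall's inequality,
\[
\theta(t)-\theta^0(t)=O(a\tau),\qquad
I(t)-I^0(t)=-a\Theta(t)g+O(a/L),\qquad \Theta(t)=\int_{t_j}^tw_j.
\]
Hence $g_j(\theta(t))=g_j(\theta^0(t))+O(a/L)$ and
\[
\nabla_If(z(t),t)=\nabla_If(z^0(t),t)-a\Theta(t)D_I^2f\,g+O(a/L).
\]
It follows that
\[
J_j[f]=-a\int w_j\,\nabla_If(z^0(t),t)\cdot g_j(\theta^0(t))\,dt
+a^2\,(g\cdot D_I^2f\,g)\int w_j\Theta\,dt+O(a^2/L).
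\]
The first term has mean zero because $z^0$ does not depend on $W_j$. Since
$\int w_j\Theta=1/2$, \eqref{eq:J2} follows from \eqref{eq:g}. In backward time
both factors $-a$ become $a$ and $\Theta$ becomes $1-\Theta$, so the second term
is unchanged.
\end{proof}

\subsection{Resonances and approximate first integrals}
Let $\mathcal K\subset\ZZ^n\times\ZZ$ be a finite symmetric set containing $0$
and the harmonics of $P$. A \emph{resonance} is a hypersurface
\[
\{I:\ k\cdot\omega(I)+k_0=0\},\qquad (k,k_0)\in\mathcal K+\mathcal K,\quad k\ne0.
\]
By C.1 it is smooth and transversal to $k$. Two vectors $(k,k_0)$ that are not
proportional give resonances which are disjoint or meet transversally. Let
$\Omega\subset\RR^n$ be the complement of all such intersections. Its complement
is a finite union of closed submanifolds of codimension two, so Brownian motion
started in $\Omega$ almost surely never leaves $\Omega$.

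A \emph{standard ball} is an open ball $O$ whose closure meets at most one
resonance. Every point of $\Omega$ is the centre of one. If the closure meets no
resonance we put $k=0$. Otherwise we let $(k,k_0)$ define the resonance and put
\[
h(I)=H_0(I)+k_0\,\frac{k\cdot I}{|k|^2},
\]
so that the resonance is the set where $k\cdot\nabla h=0$.

\begin{lem}\label{lem:nf}
Let $O$ be a standard ball. For small $\mu$ there is a smooth function
$\tilde I=I+O(\mu)$ on $O\times\TT^n\times\TT$ such that $\A\tilde I$ is the sum
of a multiple of $k$ and a term $O(\mu^3)$. If $k\ne0$, there is also a smooth
function $\tilde h=h(I)+O(\mu)$ with $\A\tilde h=O(\mu^3)$. These estimates hold
in $C^3$.
\end{lem}
\begin{proof}
This is the classical resonant normal form~\cite{AKN06}. Let $\Pi$ retain the
harmonics proportional to $(k,k_0)$, or only the mean if $k=0$. If the harmonics
of $Q(I,\theta,t)$ lie in $\mathcal K+\mathcal K$, the equation
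$\partial_t\chi+\omega\cdot\nabla_\theta\chi=Q-\Pi Q$ has a smooth solution near
$\overline O$, because its finitely many divisors do not vanish there. One Lie
transform removes the non-resonant terms of order $\mu$. The terms of order
$\mu^2$ then have harmonics in $\mathcal K+\mathcal K$, and a second transform
removes their non-resonant part. In the new variables
$(\tilde I,\tilde\theta)$ the Hamiltonian is
\[
H_0(\tilde I)+Z(\tilde I,k\cdot\tilde\theta+k_0t)+O(\mu^3),\qquad Z=O(\mu),
\]
where $Z$ depends only on $\tilde I$ if $k=0$. Hamilton's equations give the
claims, with $\tilde h=h(\tilde I)+Z$.
\end{proof}

\section{The renewed system and its diffusion limit}\label{sec:renewed}
\begin{prop}\label{prop:renewed}
For the renewed system, $s\mapsto I(Ts)$ converges in law to $I(0)+B(s)$, with
$B$ independent of $I(0)$.
\end{prop}

Call $f\in C_c^\infty(\Omega)$ \emph{adapted} if there are functions
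$f_\mu(z,t)$, supported in a fixed compact set of actions, with
$\|f_\mu-f\|_{C^3}=O(\mu)$ and $\sup|\A f_\mu|=O(\mu^3)$. Adapted functions form
a vector space. We need two lemmas, which are proved after the proposition.

\begin{lem}\label{lem:adapted}
Every $f\in C_c^\infty(\Omega)$ can be approximated by adapted functions,
simultaneously in the uniform norm and in $H^1(\RR^n)$.
\end{lem}

\begin{lem}\label{lem:diss}
Let $\phi\in C_c^\infty(\RR^n)$ and $0\le s_0<s_1<s_2$. Let $\Lambda$ be a random
variable with values in $[0,1]$, determined by the orbit up to time $Ts_0$. Then
\[
\limsup\Big|\EE\Big[\Lambda\int_{s_1}^{s_2}\Delta\phi(I(Ts))\,ds\Big]\Big|
\le\sqrt{s_2-s_1}\;\|\rho\|_2\,\|\nabla\phi\|_2 .
\]
\end{lem}

Lemma~\ref{lem:diss} is an $H^{-1}$ bound in the spirit of Kipnis and
Varadhan~\cite{KV86}. Its role is to rule out a limiting drift concentrated on
the resonances.

\begin{proof}[Proof of Proposition~\ref{prop:renewed}]
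Let $f$ be adapted and integrate \eqref{eq:df} for $f_\mu$. On a bounded interval
of $s$ the term $\A f_\mu$ contributes $O(\mu^3T)=o(1)$. There are $a^{-2}$
pulses per unit of $s$. Hence, by Lemma~\ref{lem:pulse},
\begin{equation}\label{eq:mart}
f(I(Ts))-f(I(0))-\frac12\int_0^s\Delta f(I(Ts'))\,ds'
=\sum_{t_j<Ts}\big(J_j[f_\mu]-\EE_jJ_j[f_\mu]\big)+o(1),
\end{equation}
with a uniform error. The sum is a martingale with increments $O(a)$. Its change
between $s$ and $s'$ has fourth moment at most $C(|s-s'|+a^2)^2$. So the
processes $f(I(Ts))$ are tight.

Let $\hat\Omega$ be the one-point compactification of $\Omega$. Sending
$\RR^n\setminus\Omega$ to the added point, we regard $I(Ts)$ as a continuous path
in $\hat\Omega$. By Lemma~\ref{lem:adapted}, adapted functions and constants span
a dense subspace of $C(\hat\Omega)$. Therefore the laws of these paths are tight
\cite[Theorem 3.9.1]{EK86}. Let $\hat X$ be a limit point.

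Take $s_0<s_1<s_2$ and a continuous functional $\Lambda$, with values in $[0,1]$,
of the path on $[0,s_0]$. For $f\in C_c^\infty(\Omega)$ put
\[
D(f)=\EE\Big[\Lambda\Big(f(\hat X(s_2))-f(\hat X(s_1))
-\frac12\int_{s_1}^{s_2}\Delta f(\hat X(s))\,ds\Big)\Big].
\]
By \eqref{eq:mart}, $D(f)=0$ when $f$ is adapted. By Lemma~\ref{lem:diss},
$|D(f)|\le C(\|f\|_\infty+\|\nabla f\|_2)$ for every $f$. Hence $D$ vanishes
identically, by Lemma~\ref{lem:adapted}.

Thus $\hat X$ solves the martingale problem for $\frac12\Delta$ on
$C_c^\infty(\Omega)$. By L\'evy's characterization, it is a Brownian motion until
it leaves any given compact subset of $\Omega$. It starts in $\Omega$, and
Brownian motion never leaves $\Omega$, so it is a Brownian motion for all time.
As the limiting paths lie in $\Omega$, convergence also holds for paths in
$\RR^n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:adapted}]
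If $f$ is supported in a standard ball with $k=0$, take $f_\mu=f(\tilde I)$. By a
partition of unity, every $f$ whose support avoids the resonances is adapted.

It remains to treat $f$ supported in a small standard ball $O$ centred on a
resonance. For $I$ near $\overline O$, let $\pi(I)$ be the point where the line
$I+\RR k$ meets the resonance. It depends smoothly on the component $I^\perp$ of
$I$ orthogonal to $k$. By C.1, $|h(I)-h(\pi(I))|$ is comparable to
$|I-\pi(I)|^2$. Choose $\chi\in C_c^\infty(\RR)$ equal to $1$ near $0$, and for
small $b>0$ set
\[
\chi_b(I)=\chi\Big(\frac{h(I)-h(\pi(I))}{b^2}\Big),\qquad
f^b=\chi_b\cdot(f\circ\pi)+(1-\chi_b)f .
\]
The support of the second term avoids the resonances, so that term is adapted.
The first term is compactly supported in $O$ and has the form $F(I^\perp,h(I))$
with $F$ smooth. It is adapted too, because
$\A\big(F(\tilde I^\perp,\tilde h)\big)=O(\mu^3)$ by Lemma~\ref{lem:nf}.

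Finally, $f^b-f=\chi_b(f\circ\pi-f)$ is $O(b)$, has gradient $O(1)$, and is
supported in a set of measure $O(b)$. Let $b\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:diss}]
For $t_j\ge Ts_0$ let $v_j$ be the density of the measure
$E\mapsto\EE[\Lambda\mathbf 1_{z(t_j)\in E}]$. Then $\|v_j\|_1\le1$ and
$\|v_j\|_2\le\|\rho\|_2$.

Let $\Phi$ and $\Phi^0$ be the maps given by the renewed flow and the background
flow over the $j$th pulse. Put $\psi=\Phi\circ(\Phi^0)^{-1}$ and
$u=v_j\circ(\Phi^0)^{-1}$. The Markov property gives
$v_{j+1}=\EE\,u\circ\psi^{-1}$. All these maps preserve volume, so
\[
d_j:=\|v_j\|_2^2-\|v_{j+1}\|_2^2=\EE\|u\circ\psi^{-1}-v_{j+1}\|_2^2,
\qquad\sum_jd_j\le\|\rho\|_2^2.
\]
For the same reason,
\begin{equation}\label{eq:identity}
\EE\big\langle u\circ\psi^{-1}-v_{j+1},\,\phi\circ\psi^{-1}-\phi\big\rangle
=-\big\langle u,\EE\,\phi\circ\psi-\phi\big\rangle
-\big\langle v_{j+1},\EE\,\phi\circ\psi^{-1}-\phi\big\rangle .
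\end{equation}

Let $f(\cdot,t)$ be $\phi$ composed with the background flow from time $t$ to
time $t_{j+1}$. Then $\A f=0$, and during the pulse the $I$-derivatives of $f$
differ from those of $\phi$ by $O(\tau)$. The differences
$\phi\circ\psi^{\pm1}-\phi$ are the increments of $f$ over the pulse, run
forwards and backwards. They vanish outside a fixed compact set, and
Lemma~\ref{lem:pulse} gives
\[
\EE\,\phi\circ\psi^{\pm1}-\phi=\tfrac12a^2\Delta\phi+O(a^2/L),\qquad
\EE\|\phi\circ\psi^{-1}-\phi\|_2^2=a^2\big(\|\nabla\phi\|_2^2+o(1)\big).
\]
Also $\langle u,\Delta\phi\rangle=\langle v_j,\Delta\phi\rangle+O(\tau)$.
The Cauchy--Schwarz inequality, applied to \eqref{eq:identity}, now yields
\[
\tfrac12a^2\,|\langle v_j+v_{j+1},\Delta\phi\rangle|
\le a\sqrt{d_j}\,\big(\|\nabla\phi\|_2+o(1)\big)+o(a^2).
\]
Sum over the $(s_2-s_1)a^{-2}+O(1)$ pulses between $Ts_1$ and $Ts_2$. The sums
$\sum\frac12a^2\langle v_j+v_{j+1},\Delta\phi\rangle$ differ by $o(1)$ from the
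expectation in the statement, and
$\sum a\sqrt{d_j}\le\sqrt{s_2-s_1}\,\|\rho\|_2+o(1)$.
\end{proof}

\section{Returns of the angles}\label{sec:returns}
Fix a compact set $K\subset\Omega$ and numbers $S,C_0>0$. A \emph{repetition} is
a pair of pulse times $t'<t'+t\le ST$, with $t$ an integer, such that
\[
\dist\big(\theta(t'),\theta(t'+t)\big)\le C_0\ell
\]
and the action lies in $K$ at all pulse times up to $t'+t$.

\begin{prop}\label{prop:returns}
For the renewed system, the probability that a repetition occurs tends to zero.
\end{prop}

Cover $K$ by finitely many standard balls, so that each point of $K$ has a
neighbourhood of fixed radius inside one of them. Consider an orbit from a pulse
time, relabelled as $0$, at which $I(0)=I_0\in K$. Let $O$ be such a ball for
$I_0$, and let $k$ be its resonance vector. Put
$\zeta_j=J_j[I]-\EE_jJ_j[I]$ if $I(t_j)\in O$. Otherwise let $\zeta_j$ be an
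independent uniform element of $\{-a,a\}^n$. By Lemma~\ref{lem:pulse} and
\eqref{eq:g}, the $\zeta_j$ are martingale differences of size $O(a)$, with
conditional covariance $a^2(\mathrm{Id}+O(1/L))$.

For an integer $1\le t\le N$ define
\[
Y=\sum_{0\le t_j<t}(t-t_j)\zeta_j,\qquad
\sigma^2=a^2\sum_{0\le t_j<t}(t-t_j)^2 .
\]
Then $\sigma^2$ is comparable to $t^3/T$. In particular $\sigma\le C$, and
$\sigma\ge c$ when $t=N$. Once more we state two lemmas and postpone their
proofs. Probabilities in them are conditional on the past up to time $0$.

\begin{lem}\label{lem:window}
Outside an event of probability $O(e^{-cL^2})$, we have $|Y|\le L\sigma$ and
\begin{equation}\label{eq:window}
\theta(t)-\theta(0)=t\omega(I_0)+H_0''(I_0)(Y+\lambda k)+O(\ell)
\end{equation}
for some $\lambda\in\ell\ZZ$ with $|\lambda|\le C\sqrt\eta\,t$.
\end{lem}

\begin{lem}\label{lem:ball}
For every $x\in\RR^n$ we have $\PP(|Y-x|\le\ell)\le C(\ell/\sigma)^{n-3}$.
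\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:returns}]
There are at most $CT^2ML$ pairs $(t',t)$. Since $T\le M^n$, the exceptional
events of Lemma~\ref{lem:window} have total probability $o(1)$, and we discard
them. We claim that, for a fixed pair and a fixed value of $\lambda$, the
probability of a repetition is at most
\begin{equation}\label{eq:onepair}
CL^{2n}\ell^{n-3}.
\end{equation}

Suppose that $t>N$. Apply the lemmas on the interval of length $N$ that ends at
$t'+t$. At the start of that interval $\theta(t')$ is already known. By
\eqref{eq:window} and the bound $|Y|\le CL$, a repetition forces $Y$ into one of
$O(L^n)$ known balls of radius $O(\ell)$, one for each lattice translate within
reach. As $\sigma\ge c$, Lemma~\ref{lem:ball} gives \eqref{eq:onepair}.

Suppose that $t\le N$. Apply the lemmas from time $t'$, and put
\[
\bar\sigma=\max(\sigma,\ell),\qquad x_\lambda(I)=t\omega(I)+\lambda H_0''(I)k .
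\]
Given $I_0=I(t')$, the same argument bounds the conditional probability by
\begin{equation}\label{eq:count}
C(\ell/\bar\sigma)^{n-3}\;\#\{p\in\ZZ^n:\ |x_\lambda(I_0)-p|\le CL\bar\sigma\}.
\end{equation}
By C.1, and because $|\lambda|/t\le C\sqrt\eta\to0$, the maps $x_\lambda/t$ are
uniformly bi-Lipschitz on each of our balls. So at most $C(tL)^n$ lattice points
$p$ can occur, and each occurs for a set of $I_0$ of measure at most
$C(L\bar\sigma/t)^n$. The density of $I_0$ is bounded. Hence the expectation of
\eqref{eq:count} is at most $CL^{2n}\ell^{n-3}\bar\sigma^3$, which proves
\eqref{eq:onepair}.

In case \eqref{eq:A1} we have $k=0$ and may take $\lambda=0$. The total
probability is then at most $CL^{2n+1}T^2M^{4-n}$. In case \eqref{eq:A2} there
are at most $C\sqrt\eta\,N/\ell\le CT^{1/6}M^{1/2}$ values of $\lambda$, and the
total is at most $CL^{2n+1}T^{13/6}M^{9/2-n}$. Both bounds tend to zero.
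\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
The bound on $Y$ is Azuma's inequality. The main point is to show that
$|I-I_0|\le C\sqrt\eta$ up to time $N$.

Let $R\ge1$ be a constant to be chosen. Stop the orbit at time $N$, or earlier if
$|I-I_0|$ reaches $R\sqrt\eta$. For large $M$ the stopped orbit stays inside $O$,
and the constants below do not depend on $R$.

Let $f$ be bounded in $C^3$, with $|\nabla_If|\le F$ where
$|I-I_0|\le2R\sqrt\eta$. There are at most $N/\tau$ pulses, and
$a^2N/\tau=N/T\le N^{-2}$. By Lemma~\ref{lem:pulse}, \eqref{eq:sizes} and the
maximal form of Azuma's inequality, with probability $1-O(e^{-cL^2})$ all partial
sums up to the stopping time satisfy
\begin{equation}\label{eq:sums}
\sum\EE_jJ_j[f]=O(\eta),\qquad
\sum\big(J_j[f]-\EE_jJ_j[f]\big)=O(FL/N)=O(F\sqrt\eta).
\end{equation}
We apply this to the components of $I$ and of $\tilde I-I$, for which $F=1$ and
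$F=O(\mu)$. Integrating \eqref{eq:df} for $\tilde I$ and using
Lemma~\ref{lem:nf} and \eqref{eq:sizes}, we obtain, for times $u$ up to the
stopping time,
\begin{equation}\label{eq:Idecomp}
I(u)-I_0=\sum_{t_j<u}\zeta_j+q(u)k+O(\eta),\qquad
\Big|\sum_{t_j<u}\zeta_j\Big|\le C\sqrt\eta,
\end{equation}
where $q$ is a scalar function. If $k=0$, take $q=0$. In that case
\eqref{eq:Idecomp} shows that, for a large $R$, the orbit is not stopped early.

Let $k\ne0$. Write $\nabla h(I_0)=p+yk$ with $p\perp k$, and put
$\hat y=|y|/\sqrt\eta$. The function $f=\tilde h-p\cdot\tilde I$ satisfies
$\A f=O(\mu^3)$, and for it we may take $F=C(\hat y+R)\sqrt\eta$. Hence
\eqref{eq:sums} gives
\begin{equation}\label{eq:energy}
|G(I)+y\,k\cdot(I-I_0)|\le C(\hat y+R)\eta,\qquad
G(I)=h(I)-h(I_0)-\nabla h(I_0)\cdot(I-I_0).
\end{equation}
Suppose that $|I-I_0|$ reaches $R\sqrt\eta$. At that moment $|G|$ is comparable
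to $R^2\eta$, by C.1. If $R$ is large, $|k\cdot(I-I_0)|$ is comparable to
$R\sqrt\eta$, by \eqref{eq:Idecomp}. So there is a constant $C_1\ge1$ such that,
for $R\ge C_1$, \eqref{eq:energy} implies both
\[
\hat yR\le C_1(R^2+\hat y)\qquad\text{and}\qquad R\le C_1(\hat y+1).
\]
If $\hat y>4C_1^2$, choose $R=2C_1$, which violates the first inequality.
Otherwise choose $R=C_1(4C_1^2+2)$, which violates the second. This choice
depends only on $I_0$, and with it the orbit is not stopped early.

In all cases $|I-I_0|$ and $|q|$ are $O(\sqrt\eta)$ on $[0,N]$. Therefore
$\omega(I)=\omega(I_0)+H_0''(I_0)(I-I_0)+O(\eta)$. Insert \eqref{eq:Idecomp} and
integrate over $[0,t]$. The errors add up to $O(\eta N)=O(\ell)$. We obtain
\eqref{eq:window} by taking for $\lambda$ the integral of $q$, rounded towards
zero to a multiple of $\ell$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ball}]
We use a supersolution, a device familiar from local estimates for
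martingales~\cite{AZ16}. Let $\alpha=(n-3)/2$ and $b_j=a(t-t_j)$. By
\eqref{eq:sizes}, $b_j\le\ell/L$. With sums restricted to the pulses in $[0,t]$,
define
\[
x_j=\sum_{i<j}(t-t_i)\zeta_i-x,\qquad
Q_j=\ell^2+|x_j|^2+\frac14\sum_{i\ge j}b_i^2 .
\]
The increment $D=Q_{j+1}-Q_j$ satisfies $|D|\le Cb_j\sqrt{Q_j}\le CQ_j/L$, and
\[
\EE_jD=b_j^2\big(n-\tfrac14+O(1/L)\big),\qquad
\EE_jD^2\le4b_j^2Q_j\big(1+O(1/L)\big).
\]
Taylor's formula gives
\[
\EE_jQ_{j+1}^{-\alpha}\le Q_j^{-\alpha}
-\alpha b_j^2Q_j^{-\alpha-1}\Big(n-\tfrac14-2(\alpha+1)+O(1/L)\Big).
\]
The bracket equals $3/4+O(1/L)$, so $Q_j^{-\alpha}$ is a supermartingale for
large $M$. Its initial value is at most $(\sigma^2/4)^{-\alpha}$. Its final value
is at least $(2\ell^2)^{-\alpha}$ when $|Y-x|\le\ell$. Markov's inequality
completes the proof.
\end{proof}

\section{Passage to a fixed periodic potential}\label{sec:fixed}
A \emph{test functional} is a Lipschitz function
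$G:C([0,S],\RR^n)\to[0,1]$ with bounded support, for some $S>0$. Given such a
$G$ and a bounded, compactly supported density $\rho$, put
\[
\Psi=\int G(X)\,\rho(z)\,dz,
\]
where $X$ is the path \eqref{eq:X} of the \emph{periodic} system
\eqref{eq:Hrand} with $z(0)=z$. Thus $\Psi$ is a function of the random
potential alone.

\begin{prop}\label{prop:fixed}
Along any admissible sequence, $\EE\Psi\to\EE G(B)$. Moreover, for $b>0$,
\begin{equation}\label{eq:conc}
\PP(|\Psi-\EE\Psi|>b)\le2\exp\Big(-c\,b^2\frac{M^{n-1}}{LT^2}\Big).
\end{equation}
\end{prop}
\begin{proof}
Fix a compact set $K\subset\Omega$. If $I(t_j)\in K$ and $M$ is large, the angle
moves by less than $\ell$ during the $j$th pulse. The motion in that pulse then
depends only on the variables $(\xi_{j,i},y_{j,i})$ with
$\dist(i/M,\theta(t_j))\le(2+\sqrt n)\ell$.

Reveal these variables pulse by pulse, and take $C_0=2(2+\sqrt n)$ in the
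definition of a repetition. Until a repetition occurs, the variables needed by
the periodic system have not been revealed before, so they are independent of the
past. Hence the periodic and renewed systems can be coupled so that their orbits
agree until the first repetition, or the first pulse time with $I\notin K$.

By Proposition~\ref{prop:returns}, a repetition has probability $o(1)$. By
Proposition~\ref{prop:renewed}, the upper limit of the probability of leaving $K$
before time $ST$ is as small as we wish if $K$ is large enough.
Proposition~\ref{prop:renewed} now gives $\EE\Psi\to\EE G(B)$.

Next, change one of the $M^{n+1}L$ pairs $(\xi_{j,i},y_{j,i})$. Suppose that this
changes $G(X)$ for some $z$ in the support of $\rho$. Then $G(X)\ne0$ for at least
one of the two potentials, and the corresponding orbit stays in a fixed bounded
set of actions up to time $ST$. That orbit must meet the region where the
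potentials differ. So, at one of at most $ST+1$ prescribed times, it lies in a
prescribed set of volume $O(\ell^n)$. As both flows preserve volume, $\Psi$
changes by at most $CT\ell^n$.

McDiarmid's inequality~\cite{McD89} states that a function of independent
variables, which changes by at most $d_i$ when the $i$th variable is changed,
deviates from its mean by more than $b$ with probability at most
$2\exp(-2b^2/\sum d_i^2)$. Here $\sum d_i^2\le CLT^2M^{1-n}$, which gives
\eqref{eq:conc}.
\end{proof}

Choose bounded, compactly supported probability densities $\rho_1,\rho_2,\dots$
that are $L^1$-dense among all probability densities. Choose also test
functionals $G_1,G_2,\dots$ that determine convergence in law. For instance, for
each integer $S$, take increasing Lipschitz approximations to the indicators of
finite unions of balls from a countable base. For the system $H_0+V$ with time
scale $T$, put
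\[
d(V,T)=\sum_{i,j\ge1}2^{-i-j}\Big|\int G_j(X)\rho_i\,dz-\EE G_j(B)\Big| .
\]
A sequence of systems is Brownian if $d\to0$ along it. By the continuous
dependence of solutions on the equations, $d$ is continuous on
$C^r\times(0,\infty)$.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Take $P=0$, $\mu=0$ and $a=M^{-r-1/8}$. By \eqref{eq:W},
$\|a\W\|_{C^r}\le CM^{-1/8}L^{r+1}\to0$. We have $T=M^{2r-3/4}/L$. Since
$2r-3/4>3$ and $4r-3/2<n-4$, the sequence is admissible. By
Proposition~\ref{prop:fixed}, $d(a\W,T)\to0$ in probability. It remains to choose
one suitable realization for each $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $\mathcal O_m$ be the set of $V\in C^r$ for which there are $\eps_*\in(0,1/m)$
and $c_*\in[1,1/\eps_*]$ such that
\[
d(\eps V,c_*/\eps^2)<1/m\qquad\text{for all }\eps\in[\eps_*^\beta,\eps_*].
\]
This set is open, and every $V\in\bigcap_m\mathcal O_m$ has the required
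property. By Baire's theorem it suffices to approximate each trigonometric
polynomial $P$ by elements of $\mathcal O_m$.

Put
\[
V=P+\tau^rL^{-2}\W,\qquad \eps_*=M^{-2r-5/2},\qquad c_*=M^{2r-1}L^{2r+3}.
\]
Then $\|V-P\|_{C^r}\le C/L$, and $c_*\le1/\eps_*$ for large $M$. The Hamiltonian
$H_0+\eps V$ is \eqref{eq:Hrand} with $\mu=\eps$, $a=\eps\tau^rL^{-2}$ and
$T=c_*/\eps^2$. Note that $\eps_*^\beta=M^{r-(n+1)/6}$. For
$\eps\in[\eps_*^\beta,\eps_*]$ we therefore have
\[
\mu^3T\le M^{-7/2}L^{2r+3},\qquad
M^{6r+4}\le T\le T_*:=M^{(n-2)/3}L^{2r+3}.
\]
Since $13(n-2)/18<n-9/2$, every sequence of such parameters is admissible. Hence,
for each pair $(\rho_i,G_j)$, the convergence $\EE\Psi\to\EE G_j(B)$ is uniform
over $\eps\in[\eps_*^\beta,\eps_*]$.

The potentials $V$ are bounded in $C^2$, and $G_j$ vanishes on paths that leave a
bounded set. By Gronwall's inequality, $\Psi$ is therefore a Lipschitz function
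of $\eps$ on this interval, with constant at most $e^{CT_*}$. Given $b>0$, apply
\eqref{eq:conc} at the points of a grid with spacing $be^{-CT_*}$. Since
\[
\frac{M^{n-1}}{LT_*^2}=T_*\,\frac{M}{L^{6r+10}},
\]
the sum of the probabilities over the grid tends to zero. Thus
$\sup_\eps|\Psi-\EE G_j(B)|\to0$ in probability. It follows that
$\sup_\eps d(\eps V,c_*/\eps^2)\to0$ in probability, and so
$\PP(V\in\mathcal O_m)\to1$ as $M\to\infty$.
\end{proof}

\section{Example: linked rocking blocks}\label{sec:example}
A slender rigid block that rocks without loss of energy has the piecewise-smooth
Hamiltonian \cite{Hog89,GHS14}
\[
U(u,v)=\frac{v^2}{2}-\frac{u^2}{2}+|u| .
\]
The levels $U=E\in(0,1/2)$ contain periodic orbits around the origin, and $1/2$
is the energy needed for overturning. Solving the linear equation on each side of
$u=0$ gives the period
\[
\alpha(E)=2\ln\frac{1+\sqrt{2E}}{1-\sqrt{2E}},\qquad \alpha'(E)>0.
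\]

\subsection{Many blocks with a periodic coupling}
Let $I$ be the area enclosed by a periodic orbit. Let $\theta$ be the time since
its last crossing of $u=0$ with $v>0$, divided by the period. The change of
variables $(u,v)\mapsto(I,\theta)$ is continuous, and it is smooth and symplectic
on each side of $u=0$. In these variables $E'(I)=1/\alpha$ and
$E''(I)=-\alpha'/\alpha^3<0$.

Take $n\ge18r+15$ blocks with energies in a range $[E_1,E_2]\subset(0,1/2)$.
Couple them through their rocking phases by a term
$\eps V(\theta_1,\dots,\theta_n,t)$. In the original variables this is a
continuous, piecewise $C^r$ Hamiltonian with $n$ switching manifolds. All of them
are crossed transversally, because $\dot\theta_i>0$. Extend $E(I)$ from the given
range to $\RR$, keeping $E''<0$. Then $H_0=\sum_iE(I_i)$ satisfies C.1, and
Theorem~\ref{thm:generic} applies.

So, for generic $V$ and along the corresponding values of $\eps$, the actions of
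the blocks converge to independent Brownian motions until one of the energies
leaves $[E_1,E_2]$. By Corollary~\ref{cor:drift}, this exit happens in polynomial
time for all but a vanishing proportion of the initial conditions. The level
$E_2$ may be as close to the overturning energy as we wish.

\subsection{Two blocks under quasi-periodic shaking}
If the frequencies come from the forcing, close returns are excluded by
arithmetic alone. No smallness is then needed, and we obtain a statement about
almost every orbit. We consider the model of~\cite{GHS14}, two blocks joined by a
spring of constant $\kappa$, with a quasi-periodic ground acceleration:
\begin{equation}\label{eq:blocks}
\begin{aligned}
\dot u&=v,&\qquad\dot v&=u-\sgn u+\kappa(x-u)-\delta f(t,\vartheta+\nu t),\\
\dot x&=y,&\dot y&=x-\sgn x+\kappa(u-x)-\delta f(t,\vartheta+\nu t).
\end{aligned}
\end{equation}
Here $f\in C^r(\TT\times\TT^d)$, $\nu\in\RR^d$, $\vartheta\in\TT^d$ and
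$z=(u,v,x,y)$.

The vector field is divergence-free, has locally bounded variation and grows at
most linearly. By Ambrosio's theorem~\cite{Amb04}, such a field has a unique
measure-preserving flow, defined almost everywhere. This flow depends
continuously, locally in measure, on the parameters and on $f\in C^0$.

\begin{thm}\label{thm:blocks}
Let $r\ge0$ be an integer and $d>2r$. Suppose that
$\dist(j\nu,\ZZ^d)\ge c\,j^{-1/d'}$ for all $j\ge1$ and some $c>0$, $d'>2r$, as is
the case for almost every $\nu$. Then, for every $f$ in a dense $G_\delta$ subset
of $C^r(\TT\times\TT^d)$, the solution of \eqref{eq:blocks} satisfies
\[
\sup_{t\ge0}\big(|u(t)|+|x(t)|\big)=\infty
\]
for almost every $(\kappa,\delta,\vartheta,z(0))$. That is, at least one block
overturns.
\end{thm}
\begin{proof}
If $u$ and $x$ are bounded, so are their second derivatives, and hence so are $v$
and $y$. It therefore suffices to show that bounded orbits have measure zero.

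Fix an integer $R\ge1$, and let $Q=\{|z|\le R\}$. Restrict the parameters to
$|\kappa|\le R$ and $1/R\le|\delta|\le R$. Let $m_J(f)$ be the measure of the set
of $(\kappa,\delta,\vartheta,z(0))$ with $z(0),z(1),\dots,z(J)\in Q$. It is
continuous in $f$, so $m=\inf_Jm_J$ is upper semicontinuous. By Baire's theorem it
is enough to show that every $f_0$ has arbitrarily small perturbations for which
$m$ is arbitrarily small.

Fix a small $\lambda>0$, and then a much smaller $\tau>0$, which in this proof does
not depend on $M$. Define a random function $W$ on $\TT^d$ as in \eqref{eq:Wj},
now with $\int\varphi^2=1$. Its values are bounded, with mean $0$ and variance
$1$. Let $a=M^{-r}/\log M$, and for $0\le t<1$ set
\[
f(t,\vartheta)=f_0(t,\vartheta)+a\tau^{-1}w(t/\tau)\,W(\vartheta-\nu t).
\]
Then $\|f-f_0\|_{C^r}\to0$ as $M\to\infty$. In the $j$th period the added forcing
is a single pulse, whose strength is $a\xi_j$ with $\xi_j=W(\vartheta+j\nu)$. By
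the hypothesis on $\nu$, the $\xi_j$ are independent for
$j<J=\lfloor c'M^{d'}\rfloor$, where $c'>0$ is small. Note that $Ja^2\to\infty$.

Fix $(\kappa,\delta,\vartheta)$. Let $\Phi_j$ and $\Phi_j^0$ be the flow maps over
$[j,j+1]$ for $f$ and $f_0$, and write $\Phi_j=\Phi_j^0\circ\psi_j$. The mean
density of the orbits that have remained in $Q$ is given by
\[
\rho_0=\mathbf 1_Q,\qquad \rho_{j+1}=\mathbf 1_Q\,\EE\,\rho_j\circ\Phi_j^{-1}.
\]
Thus $0\le\rho_j\le1$. With primes denoting independent copies,
\begin{equation}\label{eq:loss}
\|\rho_j\|_2^2-\|\rho_{j+1}\|_2^2\ge
\tfrac12\,\EE\|\rho_j\circ\psi_j^{-1}-\rho_j\circ(\psi_j')^{-1}\|_2^2 .
\end{equation}

Orbits that start near $\{|z|\le10R,\ |u|\ge\lambda,\ |x|\ge\lambda\}$ meet no
switching manifold during the pulse, so they obey a linear equation. Hence, on
that set,
\[
\psi_j^{-1}(z)=z+a\delta\xi_j\,e,\qquad e=(0,1,0,1)+O(\tau),
\]
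where the vector $e$ depends only on $\kappa$ and $\tau$. Put
$b=a\delta(\xi_j-\xi_j')e$ and
$Q'=\{|z|\le9R,\ |u|\ge2\lambda,\ |x|\ge2\lambda\}$. For large $M$, the right-hand
side of \eqref{eq:loss} is at least
\[
\tfrac12\,\EE\int_{Q'}|\rho_j(z+b)-\rho_j(z)|^2\,dz .
\]
With probability bounded below we have $|\xi_j-\xi_j'|\ge1$. In that case, from
any point of $Q''=Q\cap\{|u|\ge3\lambda,\ |x|\ge3\lambda\}$, a sequence of
$\lceil3R/|b|\rceil\le C/a$ steps equal to $b$ stays in $Q'$ and ends outside $Q$,
where $\rho_j=0$. The triangle inequality in $L^2$ gives
\[
\int_{Q''}\rho_j^2\le Ca^{-2}\big(\|\rho_j\|_2^2-\|\rho_{j+1}\|_2^2\big).
\]
Summing over $j<J$, we find a $j$ for which the left-hand side is at most
$C/(Ja^2)$. The mass of $\rho_j$ does not increase with $j$, so
\[
\int\rho_J\le|Q\setminus Q''|+C(Ja^2)^{-1/2}\le C\lambda+o(1),
\]
with $C$ independent of $\lambda$. Integration over the parameters gives
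$\EE\,m_J(f)\le C\lambda+o(1)$. Some realization of $f$ satisfies the same bound,
and $\lambda$ was arbitrary.
\end{proof}

\section{Conclusions}
For each finite smoothness $r$, and a number of degrees of freedom proportional
to $r$, a generic periodic potential makes the actions of a convex or concave
integrable system diffuse. This happens along a sequence of ranges of the
perturbation parameter, for every absolutely continuous distribution of initial
conditions, and the limit is Brownian motion. The description given by KAM theory
and the one predicted by Chirikov thus each apply to most orbits, at opposite ends
of the range of the ratio $r/n$.

For rocking blocks, the results give energy drift for most initial conditions in
large periodically coupled arrays. They also give overturning for almost every
initial condition of two linked blocks under generic shaking with enough
frequencies.

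Several questions remain. We do not know the critical value of $r/n$. We do not
know whether, at fixed $\eps$ and for a generic periodic $C^r$ potential, almost
every orbit drifts. The typical behaviour of two linked blocks under purely
harmonic shaking is also open.

\end{document}
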